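\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Assumption}[Theorem]{Assumption}
\setlist[itemize]{leftmargin=*}
\setlist[enumerate]{leftmargin=*,label=(\roman*),ref=(\roman*)}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title{Asymptotic shape and local survival for an infection with recovery in a moving population}
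\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Kesten--Sidoravicius model, in which an infection is carried by a Poisson system of independent random walks on $\Z^d$ and infected particles recover at a constant rate. In every dimension, for every recovery rate and every supercritical density, we prove that a surviving infection has a deterministic asymptotic shape, inside which it agrees with the process started with all particles infected. As an application we obtain local survival, in the strong form formulated by Kesten and Sidoravicius, throughout the supercritical phase. For $d\ge5$ we also show that the critical infection dies out. The proofs adapt to this conservative dynamic environment the seeds made of good marks that Faggionato and Hartarsky introduced for random connection models.
\end{abstract}

\noindent\textbf{MSC2020:} 60K35; 60K37; 82C22\\
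\textbf{Keywords:} Spread of infection; independent random walks; shape theorem; local survival; renormalisation

\section{Introduction}
\subsection{Infections in a moving population}
Place a Poisson number of particles, with mean $\mu$, at each site of $\Z^d$, and let them perform independent random walks. An infection starts from one particle and is passed on when particles meet. Infected particles become healthy, and susceptible again, at rate $\lambda$. This is an analogue of the contact process for a mobile population. The number of particles is conserved, so the environment of the infection relaxes slowly, and the usual independence between disjoint space-time regions is lost.

Kesten and Sidoravicius studied this model in three papers. Without recovery, they proved linear growth \cite{KS05} and a shape theorem \cite{KS08}. With recovery, they proved that there is a phase transition between survival and extinction \cite{KS06}. They left open what a surviving infection does. They formulated a weak and a strong form of local survival \cite[(1.4), (1.5)]{KS06}, and pointed out that their theorem gives no information on the location of the infected particles \cite[Remark~2]{KS06}. The same remark states that a special argument gives the weak form when $d=1$.

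Later progress concerns perturbative regimes. For small $\lambda$, Gracar and Stauffer \cite{GS} showed that the infection spreads with positive speed. Baldasso and Stauffer \cite{BS} proved weak local survival for small $\lambda$ when transmission is instantaneous. There are related results, for small recovery rate or large density, for epidemics with removal \cite{DS}, for the zero-range process \cite{BHO} and for Brownian particles \cite{Gr}. To our knowledge, no shape theorem was known for any $\lambda>0$, and there was no counterpart of the theorem of Bezuidenhout and Grimmett \cite{BG}, which describes the contact process up to its critical point.

\subsection{Main results}
We treat the whole supercritical phase. Let $d\ge1$ and $\lambda>0$, and let $\mu$ exceed the critical density $\mu_c(\lambda)$. We prove (Theorem~\ref{th:shape}) that, on survival, the set of sites visited by the infection by time $t$ is asymptotic to $t\cK$ for a deterministic convex body $\cK$. Inside this region the infection coincides with the one started from all particles. Both forms of local survival follow (Corollary~\ref{cor:local}), so local and global survival have the same critical density.

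For $d\ge5$ we prove moreover that the set of parameters with survival is open (Theorem~\ref{th:crit}). Hence the critical infection dies out, and the shape theorem holds whenever survival is possible. We do not determine what happens at $\mu=\mu_c(\lambda)$ when $d\le4$.

\subsection{Proof outline and origin of the ideas}
Our starting point is the way Faggionato and Hartarsky \cite{FH} extend the Grimmett--Marstrand theorem \cite{GM} to marked random connection models, building on Duminil-Copin, Kozma and Tassion \cite{DKT}. In their setting growth cannot be restarted from an arbitrary point, because its mark may be bad. They take as a seed a large set of well separated points with good marks, and show that every long path contains a seed, because bad marks do not percolate.

Here the role of the mark of a space-time point is played by the whole particle configuration around it. We call the point good if, for each $t$, the density of this configuration after diffusing for time $t$ is at least $\mu-t^{-a}$, where $a$ is slightly less than $d/4$. In Section~\ref{sec:seeds} we show that long paths contain many good points, and that the future of a good point dominates a slightly depleted Poisson system. The infection survives in the depleted system if $\mu>\mu_c(\lambda)$. For $d\ge5$ we can take $a>1$. The depletion is then summable along a path, and survival at density $\mu$ is enough.

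In Section~\ref{sec:block} we steer seeds as in \cite{BG}. A new difficulty is that the boxes given by the square-root trick could be so tall that particles diffuse across many of them, which would destroy independence. We exclude this by a bootstrap (Lemma~\ref{lem:super}). In Section~\ref{sec:renorm} we run a multi-scale renormalisation, in the spirit of \cite{Gacs,Sz}. The decoupling it needs is a variant of those in \cite{PSSS,HHSST} and relies on soft local times \cite{PT}. In Section~\ref{sec:shape} we prove that any two long infection paths that are far enough apart in time can be glued. The shape theorem is deduced from this by the Kesten--Hammersley second moment argument \cite{Ham}, using half-spaces and exposed points as in \cite{KS08}.

\section{Model and main results}
\subsection{Infection paths}
A \emph{particle} $p$ consists of a c\`adl\`ag nearest-neighbour trajectory $X_p:\R\to\Z^d$ and a locally finite set of times, its \emph{recovery marks}. Under $\nu_x$, the trajectory is a two-sided rate one simple random walk with $X_p(0)=x$, and the marks form an independent Poisson process of rate $\lambda$. Let $\omega$ be a Poisson process of particles with intensity $\mu\sum_x\nu_x$. Its law is invariant under space-time translations, time reversal and the symmetries of $\Z^d$, and it is ergodic under spatial translations. It satisfies the FKG inequality for events that increase under addition of particles \cite[Theorem~20.4]{LP}.

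\begin{Definition}[Contact rules]
Two particles are \emph{in contact} at time $t$
\begin{itemize}
\item under the \emph{arrival rule}, if at time $t$ one of them jumps onto the site of the other;
\item under the \emph{instantaneous rule}, if they occupy the same site at time $t$;
\item under the \emph{departure rule}, if at time $t$ one of them leaves a site that they shared.
\end{itemize}
\end{Definition}

The first rule is that of \cite{KS06} and the second is that of \cite{BS}. Time reversal preserves the second rule and exchanges the first with the third. All results below hold for each of the three rules.

\begin{Definition}[Infection path]
An \emph{infection path} on $[s,t]$ consists of times $s=s_0<s_1<\dots<s_k=t$ and particles $p_1,\dots,p_k$ such that $p_i$ has no recovery mark in $[s_{i-1},s_i]$ and, for $i<k$, the particles $p_i$ and $p_{i+1}$ are in contact at time $s_i$. We say that $p_1$ \emph{starts} the path and $p_k$ \emph{ends} it. Its \emph{trace} is the function equal to $X_{p_i}$ on $[s_{i-1},s_i)$ and to $X_{p_k}(t)$ at $t$.
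\end{Definition}

We may and do take $s_1,\dots,s_{k-1}$ irrational, so that paths can be cut at rational times. Statements about the location of a path refer to its trace.

Add to $\omega$ an independent particle $p_0$ with law $\nu_0$. A particle is \emph{infected} at time $t$ if it ends an infection path on $[0,t]$ started by $p_0$. The infection \emph{survives} if there are infected particles at all times. Let $\theta(\mu,\lambda)$ be the probability of survival. It is non-decreasing in $\mu$ and non-increasing in $\lambda$, and we set
\[\mu_c(\lambda)=\inf\{\mu:\theta(\mu,\lambda)>0\},\qquad \lambda_c(\mu)=\sup\{\lambda:\theta(\mu,\lambda)>0\}.\]
For the arrival rule, $0<\lambda_c(\mu)<\infty$ for all $\mu>0$ and $d\ge1$ by \cite[Theorem~1]{KS06}.

\subsection{Shape, criticality and local survival}
Let $\cV_t$ be the set of sites visited by an infected particle during $[0,t]$.

\begin{Theorem}[Asymptotic shape]\label{th:shape}
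Let $d\ge1$, $\lambda>0$ and $\mu>\mu_c(\lambda)$. There is a deterministic compact convex set $\cK\subset\R^d$, with $0$ in its interior, such that for every $\kappa\in(0,1)$, almost surely on survival, the following holds for all large $t$.
\begin{enumerate}
\item $(1-\kappa)t\cK\cap\Z^d\subset\cV_t\subset(1+\kappa)t\cK$.
\item Every site of $(1-\kappa)t\cK$ is visited by an infected particle during $[t-\sqrt t,t]$.
\item A particle located in $(1-\kappa)t\cK$ at time $t$ is infected if and only if it is infected in the process where all particles are infected at time $0$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[Extinction at criticality]\label{th:crit}
Let $d\ge5$. Then $\{(\mu,\lambda):\theta(\mu,\lambda)>0\}$ is open in $(0,\infty)^2$. In particular, $\theta(\mu,\lambda_c(\mu))=0$ and $\theta(\mu_c(\lambda),\lambda)=0$ whenever these critical values lie in $(0,\infty)$.
\end{Theorem}

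\begin{Remark}
For $d\ge5$, Theorem~\ref{th:shape} therefore applies to every $\mu>0$ and $\lambda<\lambda_c(\mu)$. For $d\le4$, it applies to every $\lambda<\lambda_c(\mu)$ provided that the monotone function $\lambda_c$ is left-continuous at $\mu$. This excludes at most countably many values of $\mu$.
\end{Remark}

\begin{Corollary}[Local survival]\label{cor:local}
Let $\mu>\mu_c(\lambda)$. Almost surely on survival, the origin carries an infected particle at arbitrarily large times. Moreover,
\[\liminf_{t\to\infty}\P(\text{the origin carries an infected particle at time }t)>0.\]
\end{Corollary}
\begin{proof}
The first claim follows from Theorem~\ref{th:shape}(ii). Let $E_t$ be the event that some infection path of $\omega$ on $[0,t]$ ends at the origin. By Proposition~\ref{prop:open} below, survival has positive probability under the time-reversed rule, so $\inf_t\P(E_t)>0$. The FKG inequality, applied conditionally on $p_0$, gives $\P(E_t\cap\{\text{survival}\})\ge\theta(\mu,\lambda)\P(E_t)$. We conclude by Theorem~\ref{th:shape}(iii).
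\end{proof}

\section{Preliminaries}
\subsection{Standing assumption and notation}
We fix a contact rule and parameters $d,\mu,\lambda$ satisfying the following.

\begin{Assumption}\label{ass}
Either \textup{(a)} $\mu>\mu_c(\lambda)$, or \textup{(b)} $d\ge5$ and $\theta(\mu,\lambda)>0$.
\end{Assumption}

By the Mecke equation \cite[Theorem~4.1]{LP}, a property holds almost surely for $p_0$ if and only if almost surely it holds for all particles of $\omega$ that are at the origin at time $0$. We therefore work in $\omega$ from now on.

We write $|\cdot|$ for the supremum norm, $\La_r=[-r,r]^d\cap\Z^d$, and $\P_{\mu'}$ for the law at density $\mu'\in[\mu/2,\mu+1]$. A \emph{dyadic} time is a power of two. Constants $c,C>0$ may change from line to line, and integer parts are omitted where harmless. For a family of particles, $\eta_s(x)$ is the number of them at $x$ at time $s$. The heat kernel satisfies $p_t(x,y)\le Ct^{-d/2}$, and we put $P_t\eta(y)=\sum_x\eta(x)p_t(x,y)$. Finally,
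\[a=\frac d4-\frac1{20},\qquad \delta_t=t^{-a}.\]

The \emph{square-root trick} is the following consequence of FKG: if $q$ increasing events have equal probabilities and their union has probability at least $1-u$, then each has probability at least $1-u^{1/q}$. We also use two standard Chernoff bounds.
\begin{enumerate}[label=(C\arabic*),ref=(C\arabic*)]
\item\label{C1} Let $Y$ be a sum of independent variables $Y_i\ge0$ with $\E Y_i^2\le b\,\E Y_i$. If $\E Y\ge y>0$, then $\P(Y\le y-s)\le\exp(-s^2/(2by))$ for $s>0$.
\item\label{C2} Let $Y=\sum_p\xi_pf(p)$ be a sum over a Poisson process, where $0\le f\le b$ and the $\xi_p$ either all equal $1$ or are independent standard exponentials. If $\E Y\le\mu+1$, then $\P(|Y-\E Y|\ge s)\le2\exp(-cs^2/b)$ for $0<s\le1$.
\end{enumerate}
For $b\le Ct^{-d/2}$, $s\ge\delta_t/4$ and $y\le\mu$, both bounds are at most $2\exp(-ct^{1/10})$.

\subsection{A bound on the speed}
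A point $(x,s)\in\Z^{d+1}$ is \emph{$m$-fast} if one of the following happens during $[s,s+1]$:
\begin{itemize}
\item some site of $x+\La_{8m}$ is visited by more than $m$ particles;
\item there is a chain of $8m$ particle jumps at increasing times, the first starting from $x$ and each of the others starting where the previous one ended.
\end{itemize}
This is an increasing event. Every step of the trace of an infection path is a particle jump. So if $(x,s)$ is not $m$-fast, a path or a single trajectory that visits $x$ during $[s,s+1]$ makes fewer than $8m$ further steps in that interval, and uses at most $8m^2$ particles to do so.

\begin{Lemma}[Speed]\label{lem:speed}
A given point is $m$-fast with probability at most $Ce^{-m/2}$.
\end{Lemma}
\begin{proof}
The number of particles visiting a site in unit time is Poisson with bounded mean, so the first event has probability at most $Cm^de^{-m}$. Until it occurs, jumps from any site of $x+\La_{8m}$ happen at rate at most $m$. The expected number of chains completed before it occurs is thus at most $m^{8m}/(8m)!\le e^{-8m}$.
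\end{proof}

\subsection{Soft local times and decoupling}
\begin{Lemma}[{Soft local times, \cite[Section~4]{PT}}]\label{lem:slt}
Consider independent walks started from deterministic sites $(y_i)$, and let $h>0$. They can be constructed together with independent standard exponentials $(\xi_i)$ and a Poisson process $\Pi$ of unit intensity on $\Z^d\times(0,\infty)$ so that the following holds, with $G(y)=\sum_i\xi_ip_h(y_i,y)$. For each $y$ and $f\ge0$, almost surely, $\eta_h(y)\ge\Pi(\{y\}\times(0,f])$ if $G(y)\ge f$, and $\eta_h(y)\le\Pi(\{y\}\times(0,f])$ if $G(y)\le f$.
\end{Lemma}

An event is \emph{supported} in a space-time box if it is determined by the trajectories that visit the box, restricted to its time interval.

\begin{Lemma}[Decoupling]\label{lem:dec}
Let $s$ be large and $\mu'\in[2\mu/3,\mu+1/2]$. Let $B_1,B_2$ be boxes of duration at most $s$ and width at most $s^3$, separated by at least $s$ in time or by at least $s^{2/3}$ in space. Let $A_i$ be supported in $B_i$. If both events are decreasing, then
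\[\P_{\mu'}(A_1\cap A_2)\le\P_{\mu''}(A_1)\P_{\mu''}(A_2)+\exp(-s^{1/30})\]
with $\mu''=\mu'-s^{-a-1/40}$. If both are increasing, the same holds with $\mu''=\mu'+s^{-a-1/40}$.
\end{Lemma}
\begin{proof}
Suppose that $B_2$ starts a time $h\ge s$ after $B_1$ ends. Condition on the past at the end of $B_1$ and apply Lemma~\ref{lem:slt}. The points of $\Pi$ below height $\mu''$ start a Poisson system of density $\mu''$ that is independent of $A_1$. Unconditionally, \ref{C2} applies to $G(y)$, which has mean $\mu'$. So, except with probability $Cs^{3d}\exp(-cs^{1/20})$, we have $|G(y)-\mu'|\le|\mu''-\mu'|$ for all $y$ within distance $s$ of the base of $B_2$. At these sites one system then contains the other, in the required order, and we let the common particles move together. The probability that a particle of either system enters $B_2$ from farther away is at most $Ce^{-cs}$.

Otherwise both boxes lie in a time interval of length $3s$. The probability that some particle visits both is at most $C\exp(-cs^{1/3})$. The particles that visit $B_1$ are independent of those that do not, and the claim follows.
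\end{proof}

\subsection{Sparse defects}
Set $b_k=10^62^k$, $R_0=1$ and $R_{k+1}=b_k^2R_k$. Let $\beta_k=\exp(-A(3/2)^k)$, where $A=A(d)$ is so large that
\begin{equation}\label{eq:A}
\sum_{k\ge0}(21b_k^2)^{2d+2}\beta_k^{1/2}\le\frac1{100}.
\end{equation}
Since $\log R_k$ is of order $k^2$, we have $R_{k+1}=R_k^{1+o(1)}$, and $\beta_k$ decays faster than any power of $R_k$.

\begin{Definition}[Defects]\label{def:defects}
Given random sets $D_k\subset R_k\Z^{d+1}$, put $U_0=D_0$. For $k\ge1$, let $U_k$ consist of $D_k$ and of those $v\in R_k\Z^{d+1}$ for which there are $v_1,v_2\in U_{k-1}$ within distance $10R_k$ of $v$ with $|v_1-v_2|>100R_{k-1}$.
\end{Definition}

\begin{Lemma}[Defects are sparse]\label{lem:cascade}
There are $S_0$ and $\e_0=\e_0(d)>0$ such that, for $\mu'\in[3\mu/4,\mu]$, we have $\P_{\mu'}(v\in U_k)\le\beta_k$ for all $k$ and $v$ in each of the following cases.
\begin{enumerate}
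\item Let $S\ge S_0$ and $S^{2/3}\le L\le S^2$. The events $\{(z,j)\in D_k\}$ are all increasing or all decreasing. Each is supported in $(Lz+\La_{20R_kL})\times[S(j-20R_k),S(j+20R_k)]$ and has probability at most $\beta_k/2$ at all densities within $\delta_{R_kS}/8$ of $\mu'$.
\item $D_k=\varnothing$ for $k\ge1$, and $\P_{\mu'}(F\subset D_0)\le\e_0^{|F|}$ for every finite set $F$ whose points are at mutual distance more than $100$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) By induction, $\{v\in U_k\}$ has the monotonicity and the support stated for $\{v\in D_k\}$. We show inductively that its probability is at most $\beta_k$ at all densities within $\delta_{R_kS}/8$ of $\mu'$. Apply Lemma~\ref{lem:dec} with $s=40R_kS$. For $S_0$ large and all $k$, we have $\delta_{R_{k+1}S}/8+s^{-a-1/40}\le\delta_{R_kS}/8$ and $\exp(-s^{1/30})\le\beta_k^2$. By a union bound over $v_1,v_2$ and \eqref{eq:A}, the probability at level $k+1$ is at most
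\[\beta_{k+1}/2+2(21b_k^2)^{2d+2}\beta_k^2\le\beta_{k+1}.\]

(ii) If $v\in U_k$, unfolding the definition gives $2^k$ points of $D_0$ at mutual distance more than $100$. The number $N_k$ of possible such sets satisfies $N_{k+1}\le(21b_k^2)^{2d+2}N_k^2$, so $N_k\le C(d)^{2^k}$. Take $\e_0=e^{-A}/C(d)$.
\end{proof}

\section{Good points, seeds and depletion}\label{sec:seeds}
We use scales
\begin{equation}\label{eq:scales}
T\gg M\gg r\gg n\gg1/\e\gg1.
\end{equation}
Here $\e$ is small depending only on $d$, each further scale is large depending on those to its right, and $r$ is dyadic.

\begin{Definition}[Depleted system]
Give the particles of $\omega$ independent labels, uniform in $(0,\mu)$. A particle is \emph{activated} at the first dyadic time $t\ge r$ at which it lies in $\La_{t^2}$ and its label is at most $\mu-5\delta_t$. The \emph{depleted system} consists of the particles from their activation on. A \emph{source path} is an infection path of the depleted system that starts in $\La_n$ at time $r+1$.
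\end{Definition}

The law of the depleted system is invariant under permutations and reflections of the coordinates. Each particle is activated independently of the others, so the FKG inequality still applies.

\begin{Lemma}[Survival under depletion]\label{lem:surv}
For every $T>r+1$, with probability at least $1-\e$ some source path reaches time $T$.
\end{Lemma}
\begin{proof}
Under Assumption~\ref{ass}(a), fix $\mu'\in(\mu_c(\lambda),\mu)$ and keep only the particles with label at most $\mu'$. Under (b), keep all particles. By ergodicity we can fix $n$, independent of $r$ and $T$, so that with probability at least $1-\e/2$ the kept particles contain an infection path on $[r+1,T]$ starting in $\La_n$. Select one, without further reference to the labels.

By Lemma~\ref{lem:speed}, with probability tending to $1$ as $r\to\infty$, there is no $t^{1/20}$-fast point in $\La_{t^2}\times[0,2t]$ for any dyadic $t\ge r$. On this event, during $[t,2t]$ the selected path stays in $\La_{t^2/2}$ and uses at most $Ct^{11/10}$ particles, all of which were in $\La_{t^2}$ at time $t$. It is therefore a source path unless, for some $t$, one of these particles has label above $\mu-5\delta_t$. In case (a) this is impossible for large $r$. In case (b) we have $a\ge6/5$. Given the unlabelled particles, the probability is then at most $C\sum_tt^{11/10-a}\le Cr^{-1/10}$, the sum being over dyadic $t\ge r$.
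\end{proof}

\begin{Definition}[Good points]
For a family of particles and a dyadic $t$, the point $(x,s)\in\Z^d\times\R$ is \emph{$t$-deficient} if
\[\sum_{z:|z-y|\le t}\eta_s(z)p_t(z,y)<\mu-\delta_t\qquad\text{for some }y\in x+\La_{2t^2}.\]
It is \emph{$T$-good} if it is not $t$-deficient for any dyadic $t\in[r,T]$.
\end{Definition}

Being $t$-deficient is a decreasing property of $\eta_s$ restricted to $x+\La_{3t^2}$.

\begin{Lemma}[Good points dominate the depleted system]\label{lem:couple}
Let $\eta_0$ be obtained by removing one particle from a deterministic configuration in which some site of $\La_1$ is $T$-good. Independent particles started from $\eta_0$, called walkers, can be coupled with the depleted system so that, with probability at least $1-\e$, the particles activated by time $T$ coincide from their activation on with distinct walkers, recovery marks included.
\end{Lemma}
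\begin{proof}
The positions of the particles activated at a dyadic time $t$ form a Poisson process, with a deterministic intensity $\iota_t$ supported in $\La_{t^2}$. This process is independent of the particles activated earlier, and its points subsequently evolve as independent particles.

We build the coupling for $t=r,2r,\dots$ in turn. Put $h=r$ if $t=r$, and $h=t/2$ otherwise. Let $\zeta$ be the configuration of active particles at time $t-h$, and suppose they have all been matched with walkers. Matched pairs evolve together. Apply Lemma~\ref{lem:slt} to the unmatched walkers $\eta_{t-h}-\zeta$, and take the points of $\Pi$ below the graph of $\iota_t$ as the newly activated particles. These can be matched with walkers if $G\ge\iota_t$ on $\La_{t^2}$. If this fails, we continue the two systems independently.

All particles active at time $t$ have label at most $\mu-5\delta_t$, so
\[\iota_t(y)+\E P_h\zeta(y)\le\mu-5\delta_t .\]
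For $y\in\La_{t^2}$ and $t\le T$, goodness gives $\E P_h\eta_{t-h}(y)=P_t\eta_0(y)\ge\mu-\delta_t-Ct^{-d/2}\ge\mu-2\delta_t$. By \ref{C1} and \ref{C2}, except with probability $C\exp(-ct^{1/10})$,
\[P_h\eta_{t-h}(y)\ge\mu-3\delta_t\qquad\text{and}\qquad P_h\zeta(y)\le\E P_h\zeta(y)+\delta_t .\]
The conditional mean of $G(y)$ is then at least $\iota_t(y)+\delta_t$, and \ref{C1} gives $G(y)\ge\iota_t(y)$ up to the same error. The total error is at most $C\sum_{t\ge r}t^{2d}\exp(-ct^{1/10})\le\e$.
\end{proof}

By a \emph{trace} we now mean any c\`adl\`ag nearest-neighbour function from a time interval to $\Z^d$. For a space-time box $B$, let $\cH_T(B)$ be the increasing event that
\begin{itemize}
\item no point of $B$ is $t$-deficient for a dyadic $t\in(\sqrt T,T]$, and
\item every trace in $B$ of duration $\sqrt T$ contains a $T$-good point with rational time.
\end{itemize}
The next lemma is our counterpart of the fact, used in \cite{FH}, that bad marks do not percolate.

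\begin{Lemma}[Long paths contain good points]\label{lem:good}
The following events have probability tending to $1$ as $T\to\infty$, uniformly in the stated parameters.
\begin{enumerate}
\item $\cH_T(B)$ under $\P_{\mu'}$, where $\mu'\ge\mu-\delta_T/4$ and the sides of $B$ are at most $T^{10}$.
\item $\cH_T(\La_{t^2/4}\times[t,t^{3/2}])$ for the depleted system, where $t$ is dyadic, $10T\le t\le T^4$ and $20\delta_t\le\delta_T$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) We may assume $\mu'\le\mu$. First, for dyadic $t\ge r$ and any density at least $\mu-\delta_t/2$,
\begin{equation}\label{eq:def}
\P\big((x,s)\text{ is $t$-deficient for some }s\in[0,1]\big)\le\exp(-t^{1/11}).
\end{equation}
Indeed, cut $[0,1]$ into intervals of length $t^{-d}$, and in each of them count only the particles that do not jump. The resulting sums have mean at least $\mu-3\delta_t/4$, so \ref{C2} and a union bound apply.

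Take $L=S=r^3$ and $R_{-1}=0$. Let $v\in D_k$ if some point within distance $R_kS$ of $Sv$ is $t$-deficient for a dyadic $t\in[r,T]$ with $R_{k-1}S<t^3\le R_kS$. For such $t$, densities within $\delta_{R_kS}/8$ of $\mu'$ are at least $\mu-\delta_t/2$. By \eqref{eq:def}, Lemma~\ref{lem:cascade}(i) applies if $r$ is large. Let $k_*$ be maximal with $2R_{k_*}S\le\sqrt T$, so that $(R_{k_*}S)^{1/3}\ge T^{1/7}$ for large $T$. With probability tending to $1$, no point of $SU_{k_*}$ lies within distance $\sqrt T$ of $B$, and by \eqref{eq:def} no point of $B$ is $t$-deficient with $T^{1/7}<t\le T$. Assume this.

Say that a piece of a trace \emph{crosses} $v$ at level $k$ if it starts within distance $R_kS/2$ of $Sv$, stays within distance $R_kS$ of it, and ends at distance at least $0.9R_kS$. A trace in $B$ of duration $\sqrt T$ has a piece crossing some $v\notin U_{k_*}$ at level $k_*$. Suppose that a piece crosses $v\notin U_k$ at level $k\ge1$. It passes at distances about $0.6R_kS$ and $0.8R_kS$ from $Sv$. It therefore has sub-pieces crossing two vertices at level $k-1$ that are more than $100R_{k-1}$ apart, and one of these is not in $U_{k-1}$. We obtain nested pieces down to level $0$. The last one has positive duration, and all its points are $T$-good.

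(ii) The particles with label at most $\mu-5\delta_t$ form a system to which (i) applies. With probability tending to $1$, those of them that visit $\La_{t^2/2}$ during $[t,t^{3/2}]$ were in $\La_{t^2}$ at time $t$, and so are active. As $3T^2\le t^2/4$, the claim follows.
\end{proof}

\begin{Definition}[Seed]
A \emph{$T$-seed} is a set of $M$ points $(x_i,s_i)$, with rational times satisfying $s_{i+1}\ge s_i+r+1$, each of which is $T$-good and carries an infected particle.
\end{Definition}

On $\cH_T(B)$, every path of infected particles in $B$ of duration $2M\sqrt T$ contains a $T$-seed, and every $\sqrt T$-seed in $B$ is a $T$-seed. In the depleted system, the infected particles are those that end source paths.

For the next lemma, consider any locally finite family of particles which, during the relevant time interval, move and receive marks independently of each other and of the past. Let $W$ be a deterministic space-time region. Suppose we are given a set of infected particles at each time, determined by the past, such that every infection path in $W$ started by an infected particle is ended by an infected particle.

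\begin{Lemma}[Seed to seed]\label{lem:restart}
Let $n+3\le L\le\infty$, and let $Z,Z'$ be deterministic space-time sets, with $Z$ bounded in time. Suppose that for each $(x,s)\in Z$ there is $y\in x+\La_1$ with the following properties:
\begin{itemize}
\item $(y+\La_L)\times[s,s+T]\subset W$;
\item with probability at least $1-u$, the depleted system has a $\sqrt T$-seed in $Z'-(y,s)$ whose points are reached by source paths in $\La_L\times[0,T]$.
\end{itemize}
Then
\[\P\big(Z\text{ contains a $T$-seed and }Z'\text{ contains no $\sqrt T$-seed}\big)\le u+3\e.\]
\end{Lemma}
\begin{proof}
Fix $h\in(0,1)$ with $\mu|\La_n|(1+\lambda)h\le\e$. A \emph{trial} at $(x,s)$ consists in choosing an infected particle there, the \emph{runner}. The trial \emph{succeeds} if during $[s,s+r+1]$ the runner has no mark and stays in $x+\La_{n+2}$, and during the last $h$ units of this interval it enters and leaves every site of $x+\La_{n+1}$. Given the past, this has a fixed probability $\pi>0$. Choose $M$ with $(1-\pi)^M\le\e$.

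By monotone convergence, we may restrict the seeds in $Z$ to have times in $(1/q!)\Z$ for a fixed $q$. Make a trial at the first such time when $Z$ has a $T$-good point carrying an infected particle. Wait for time $r+1$, and repeat until a trial succeeds. If $Z$ contains a $T$-seed, we either succeed or make at least $M$ trials. So the probability that there is a seed but no success is at most $\e$.

Condition on the past at the start $(x,s)$ of a given trial, and on its success. The particles other than the runner are still independent. Apply Lemma~\ref{lem:couple} to them, with $(y,s)$ as origin. Except with probability $\e$, the coupling works. Except with probability $\e$, the particles of the depleted system that are in $\La_n$ at time $r+1$ have no jump and no mark in $[r+1-h,r+1]$. Under each contact rule, the runner then infects all of them. Hence every source path in $\La_L\times[0,T]$ translates to a path of infected particles. Goodness is increasing, so a seed of the depleted system translates to a seed. The conditional probability that $Z'$ has no $\sqrt T$-seed is thus at most $u+2\e$. At most one trial succeeds, so summing over trials completes the proof.
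\end{proof}

\section{From seeds to blocks}\label{sec:block}
\subsection{Spreading faster than diffusion}
\begin{Lemma}[Superdiffusive spreading]\label{lem:super}
There are arbitrarily large dyadic $T$ such that, with probability at least $1-4\sqrt\e$, some source path reaches $\{x_1\ge T^{9/10}\}$ by time $T$.
\end{Lemma}
\begin{proof}
Let $u(\rho,T)$ be the probability that the depleted system has no $\sqrt T$-seed in $\{x_1\ge\rho\}\times[0,T]$. Put $K=2^{60}$. We claim that for large dyadic $T$, uniformly in $\rho\ge0$,
\begin{equation}\label{eq:rec}
u(0,8KT)\le\sqrt{2\e},\qquad u\big(K(\rho+1),8KT\big)\le2\sqrt{2\e}+K^2\big(u(\rho,T)+3\e\big)^2+o(1).
\end{equation}
Let $t_1=4KT$, $t_2=6KT$ and $I_i=[t_i,t_i+2KT)$. By Lemmas~\ref{lem:speed} and~\ref{lem:good}(ii), with probability $1-o(1)$ all source paths stay in $\La_{T^2}$ until time $8KT$, and $\cH_T(\La_{T^2}\times I_i)$ holds for $i=1,2$. Define
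\[Z^i_j=\{x_1\ge j(\rho+1)\}\times[t_i,t_i+(j+1)T],\qquad 0\le j\le K.\]
By Lemma~\ref{lem:surv}, with probability at least $1-2\e$ some source path contains $2M$ points that are $T$-good and have rational times in $[t_i,t_i+T]$ at least $r+1$ apart. At least $M$ of them have $x_1\ge0$, or at least $M$ have $x_1\le0$. By the square-root trick, $Z_0^i$ contains a $T$-seed with probability at least $1-\sqrt{2\e}$. Since $T\ge\sqrt{8KT}$, this gives the first bound in \eqref{eq:rec}.

Let $F_i$ be the event that the infection stays in $\La_{T^2}$ during $I_i$, that $\cH_T(\La_{T^2}\times I_i)$ holds, and that $Z^i_0$ contains a $T$-seed while $Z^i_K$ does not. On $F_i$ there is $j<K$ such that $Z^i_j$ contains a $T$-seed and $Z^i_{j+1}$ contains no $\sqrt T$-seed. No particle is activated during $(4KT,8KT)$. We can therefore apply Lemma~\ref{lem:restart} to the depleted system itself, with $L=\infty$ and $y=x+e_1$. Given the past at time $t_i$, the probability of $F_i$ is thus at most $K(u(\rho,T)+3\e)$. Since $F_1$ is determined by time $t_2$, the probability of $F_1\cap F_2$ is at most the square of this. The second bound follows.

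For $\e\le10^{-4}K^{-4}$ and a large dyadic $T_0$, iterating \eqref{eq:rec} gives $u(K^k,(8K)^kT_0)\le4\sqrt\e$ for all $k\ge1$. As $K>(8K)^{9/10}$, the lemma holds with $T=(8K)^kT_0$ and $k$ large.
\end{proof}

From now on $T$ is a sufficiently large value given by Lemma~\ref{lem:super}. Let $L$ be the largest integer such that, with probability at least $1-\e^{1/3}$, some source path reaches $\{|x|=L\}$ by time $T$. Lemmas~\ref{lem:super} and~\ref{lem:speed} give
\begin{equation}\label{eq:L}
T^{9/10}\le L\le T^{11/10}.
\end{equation}
For $\sigma\in\{-1,1\}^d$ and $1\le i\le d$, set $O^\sigma=\{x\in\La_L:\sigma_jx_j\ge-T^{3/5}\text{ for all }j\}$ and
\[F^{i,\sigma}=\{x\in O^\sigma:\sigma_ix_i\ge L-T^{3/5}\}\times[0,T],\qquad F^{0,\sigma}=O^\sigma\times[T/2,T].\]

\begin{Lemma}[Seeds near the faces]\label{lem:faces}
Let $\e_1=2\e^{1/(3d2^d)}$. For each $0\le i\le d$ and each $\sigma$, with probability at least $1-\e_1$ the depleted system has a $\sqrt T$-seed in $F^{i,\sigma}$ whose points are reached by source paths in $\La_L\times[0,T]$.
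\end{Lemma}
\begin{proof}
Let $A_1$ be the event that no source path leaves $\La_L$ by time $T$, and $A_2$ the event that no source path reaches time $T$ inside $\La_L$. Both are decreasing. By the choice of $L$ we have $\P(A_1)>\e^{1/3}$, and by Lemma~\ref{lem:surv} we have $\P(A_1\cap A_2)\le\e$. So FKG gives $\P(A_2)\le\e^{2/3}$.

By the square-root trick, with probability at least $1-\e_1/2$ some source path in $\La_L\times[0,T]$ ends at a point $(x,s)$ with $\sigma_jx_j\ge0$ for all $j$, and with $\sigma_ix_i=L$ if $i\ge1$, or $s=T$ if $i=0$. With probability $1-o(1)$ this box contains no $T^{1/20}$-fast point. Then $s\ge T^{4/5}$ by \eqref{eq:L}, and the last $\sqrt T$ units of time of the path lie in $F^{i,\sigma}$. Finally, apply Lemma~\ref{lem:good}(ii) with $\sqrt T$ in place of $T$ and a dyadic $t\in[T^{3/4}/2,T^{3/4}]$. With probability $1-o(1)$ the event $\cH_{\sqrt T}(\La_L\times[T^{3/4},T])$ holds, and then this last part of the path contains a $\sqrt T$-seed.
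\end{proof}

\subsection{The block estimate}
Set $J=4d$, $S=(J+2)T$ and $B=\La_{8L}\times[0,T^2]$. A \emph{local system} consists of independent particles started at time $0$ from a finite configuration $\chi$ in $\La_{9L}$. Its \emph{completion} is obtained by adding independent Poisson particles, of density $\mu$, outside $\La_{9L}$ at time $0$. We call $\chi$ \emph{poor} if $\cH_T(B)$ fails for the completion with probability more than $\e$. This is a decreasing property of $\chi$. By Lemma~\ref{lem:good}(i) and Markov's inequality,
\begin{equation}\label{eq:poor}
\P_{\mu'}(\eta_0|_{\La_{9L}}\text{ is poor})\to0\quad\text{as }T\to\infty,\text{ uniformly in }\mu'\ge\mu-\delta_T/4.
\end{equation}

\begin{Definition}[Input and failure]
An \emph{input} is a rule that, at each integer time in $[0,S]$, declares some particles of the local system infected, using only the past. The system \emph{fails} if both of the following hold, where all paths use only its own particles.
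\begin{itemize}
\item Some particle starts, when it is declared, an infection path of duration $T^{2/3}$ in $\La_{4L}$.
\item For some $z\in\La_1$, no particle starts, when it is declared, an infection path in $\La_{8L}$ that is in $Lz+\La_{3L}$ at time $2S$ and lasts until time $2S+T^{2/3}$.
\end{itemize}
\end{Definition}

\begin{Lemma}[Block estimate]\label{lem:block}
Suppose that $\chi$ is not poor and has at most $T^{2d}$ particles. For every input and every recovery rate $\lambda'\in[\lambda,\lambda+T^{-4d}]$, the probability of failure is at most $\e_0^3$.
\end{Lemma}
\begin{proof}
The additional marks of rate $\lambda'-\lambda$ appear before time $3S$ with probability $o(1)$, so we may take $\lambda'=\lambda$. Work in the completion. By \eqref{eq:L}, the added particles enter $\La_{8L}$ before time $3S$ with probability $o(1)$. Fix $z\in\La_1$. Call a particle infected if it is reached from a declared particle by an infection path in
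\[W=\big(\La_{8L}\times[0,2S)\big)\cup\big((Lz+\La_{3L})\times[2S,\infty)\big).\]
On $\cH_T(B)$, the first condition for failure gives a $T$-seed in $Z_0=\La_{4L}\times[0,S+T]$.

We define deterministic sets $Z_1,\dots,Z_{5J+10}$ by
\[Z_{j+1}=\bigcup_{(x,s)\in Z_j}\big((x,s)+F^{i_j,\sigma(x)}\big).\]
Here $\sigma(x)$ points towards $Lz$, in the sense that $\sigma_l(x)(x-Lz)_l\le0$ for all $l$. The first $J$ indices $i_j$ take each of the values $1,\dots,d$ four times, and the remaining $4J+10$ indices are $0$.

Let $o_l$ be the absolute value of the $l$-th coordinate of $x-Lz$. Initially $o_l\le5L$. After one step it is at most $\max(o_l+T^{3/5},L)$, and it is at most $\max(o_l-L+T^{3/5},L)$ if $l=i_j$. So during the first $J$ steps the boxes $(x+\La_L)\times[s,s+T]$ lie in $\La_{8L}\times[0,2S)$. Afterwards all $o_l$ are at most $2L$, so $x+\La_L\subset Lz+\La_{3L}$. All these boxes therefore lie in $W\cap B$. Moreover, every point of the last set has time at least $(4J+10)T/2=2S+T$.

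Apply Lemma~\ref{lem:restart} to each pair $Z_j,Z_{j+1}$, with $y=x$ and with $u=\e_1$ from Lemma~\ref{lem:faces}. On $\cH_T(B)$, each $\sqrt T$-seed obtained is again a $T$-seed. A seed in the last set provides the required path for $z$. The probability of failure is thus at most $\e+o(1)+3^d(5J+10)(\e_1+3\e)$, which is less than $\e_0^3$ when $\e$ is small in terms of $d$.
\end{proof}

\section{Renormalisation and proof of Theorem~\ref{th:crit}}\label{sec:renorm}
\subsection{Cells}
Consider the stationary system with parameters
\begin{equation}\label{eq:par}
\mu'\in[\mu-\delta_T/8,\mu],\qquad\lambda'\in[\lambda,\lambda+T^{-4d}].
\end{equation}
At some integer time, infect a set of particles determined by the past. Let the infection spread along the paths that lie in a deterministic space-time region $W$.

\begin{Definition}[Cells]
The local system of the \emph{cell} $(z,j)\in\Z^{d+1}$ consists of the particles in $Lz+\La_{9L}$ at time $(j-1)S$, viewed from $(Lz,(j-1)S)$. Its input declares those of its particles that are currently infected. The cell is
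\begin{itemize}
\item \emph{occupied} if, at some integer time in $[(j-1)S,jS]$, an infected particle in $Lz+\La_{3L}$ starts an infection path of duration $T^{2/3}$;
\item \emph{poor} if the initial configuration of its local system is poor;
\item \emph{fast} if $(Lz+\La_{9L})\times[(j-1)S,(j+1)S]$ contains a $T^{1/20}$-fast point, or if during this time interval some particle visits both $Lz+\La_{4L}$ and the complement of $Lz+\La_{9L}$;
\item \emph{failed} if it is not poor, and its local system has at most $T^{2d}$ particles and fails.
\end{itemize}
\end{Definition}

If a cell is not fast, its local system has at most $T^{2d}$ particles. Moreover, a path that makes it occupied stays in $Lz+\La_{4L}$ and uses only local particles. We thus have the following rule.
\begin{enumerate}[label=(P),ref=(P)]
\item\label{P} Let $(z,j)$ be occupied and neither poor, fast nor failed, with $(Lz+\La_{8L})\times[(j-1)S,(j+2)S]\subset W$. Then for each $z'\in z+\La_1$ the cell $(z',j+1)$ is occupied, and $Lz'+\La_{3L}$ contains an infected particle at time $(j+1)S$.
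\end{enumerate}
Apply Definition~\ref{def:defects} three times, taking for $D_0$ the poor, the fast and the failed cells, and $D_k=\varnothing$ for $k\ge1$. From now on $U_k$ denotes the union of the three resulting sets.

\begin{Lemma}[Probability of defects]\label{lem:U}
For all $k$ and $v$, we have $\P(v\in U_k)\le3\beta_k$.
\end{Lemma}
\begin{proof}
For poor and fast cells we use Lemma~\ref{lem:cascade}(i). Its hypotheses hold for large $T$ by \eqref{eq:L}, \eqref{eq:poor} and Lemma~\ref{lem:speed}.

For failed cells we check the hypothesis of Lemma~\ref{lem:cascade}(ii). Consider first $q$ cells with the same $j$, at mutual distance more than $100$, and condition on the past at time $(j-1)S$. We may assume that each initial configuration is as in Lemma~\ref{lem:block}. The local systems are disjoint and evolve independently, but their inputs may depend on each other. For one local system and an integer $0\le s\le S$, let $f_s$ be the maximal conditional probability of failure, given its history up to its own time $s$ and the declarations made before $s$. There are finitely many possible declarations at each time. So $f_s$ is defined by backward induction and is attained by some input, and Lemma~\ref{lem:block} gives $f_0\le\e_0^3$. Let $f_{S+1}$ be the indicator of failure. Under the actual inputs each $(f_s)$ is a non-negative supermartingale. Given the past of the whole system at step $s$, the $q$ variables $f_{s+1}$ are independent. Their product is therefore a supermartingale, and all $q$ cells fail with conditional probability at most $\e_0^{3q}$.

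Whether $(z,j)$ is failed is determined by time $(j+2)S$, when the local systems of layer $j+3$ start. Given $F$, keep the cells in the most common residue class of $j$ modulo $3$ and condition on the layers in turn. This gives the bound $\e_0^{|F|}$.
\end{proof}

\subsection{Paths that avoid the defects}
This subsection is deterministic. Definition~\ref{def:defects}, applied at the vertex of $R_{k+1}\Z^{d+1}$ nearest to $u$, gives the following.
\begin{enumerate}[label=($*$),ref=($*$)]
\item\label{star} If $\dist(u,U_{k+1})>R_{k+1}$, then the points of $U_k$ within distance $9R_{k+1}$ of $u$ are covered by at most three balls of radius $100R_k$ centred in $U_k$.
\end{enumerate}
A cell $u$ is \emph{$k$-regular} if $\dist(u,U_i)>b_iR_i$ for all $i<k$. An \emph{oriented path} makes steps from $(z,j)$ to $(z',j+1)$ with $|z'-z|\le1$. The \emph{slope} of a segment is its spatial displacement divided by its duration. Put $\rho_0=0$ and $\rho_{k+1}=50b_kR_k$, so that $\rho_k\le R_k$.

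\begin{Lemma}[Regular cells]\label{lem:reg}
\leavevmode
\begin{enumerate}
\item Let $\dist(u,U_k)>R_k$. A sequence of cells that starts at $u$, has steps of norm at most $1$ and reaches distance $\rho_k$ from $u$ contains a $k$-regular cell within distance $\rho_k$ of $u$.
\item Among $R_k$ consecutive cells on a coordinate line, all at distance more than $R_k$ from $U_k$, a proportion at least $9/10$ are $k$-regular.
\item Let $u,u'$ be $k$-regular. Suppose that the segment from $u$ to $u'$ has duration at least $R_k$ and slope at most $1/2$, and is at distance more than $5R_k$ from $U_k$. Then an oriented path from $u$ to $u'$ avoids $U_0$ and stays within distance $R_k$ of the segment.
\end{enumerate}
\end{Lemma}
\begin{proof}
We use induction on $k$. Items (i) and (ii) are trivial for $k=0$. In passing from $k$ to $k+1$ we write $b=b_k$ and $R=R_k$, and we use the three balls from \ref{star}.

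(i) The distances from $u$ to the points within $2bR$ of the balls lie in three intervals of length at most $5bR$. So the sequence has a cell $u'$ with $|u'-u|\le40bR$ and $\dist(u',U_k)>2bR$. By induction it has a $k$-regular cell within distance $R$ of $u'$. This cell is $(k+1)$-regular.

(ii) Cut the cells into $b^2$ runs of length $R$. All but $15b$ of the runs are at distance more than $bR$ from $U_k$, and in those every $k$-regular cell is $(k+1)$-regular. So the proportion of irregular cells grows by at most $15/b_k$ at each level, and $\sum_k15/b_k<1/10$.

(iii) We prove the claim for slopes up to $\varsigma_k$, where $\varsigma_0=1$ and $\varsigma_{k+1}=\varsigma_k-10^5/b_k>1/2$. For $k=0$, round down the coordinates along the segment.

At level $k+1$, cut the segment at integer times into pieces of duration between $b^2R$ and $2b^2R$. By (i), we can move each interior cut point in space, by at most $51bR$, to a $(k+1)$-regular cell. Let $w,w'$ be the ends of one of the new pieces. For $i=1,\dots,4$, form a broken line from $w$ to $w'$ by shifting the point of the piece at the integer time nearest its middle by $10^3i\,bR\,e_1$. All slopes are at most $\varsigma_{k+1}+2\cdot10^4/b\le1$. At a time at distance $\tau$ from the nearer end, two different broken lines are at least $10^3\tau/b$ apart in space.

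Suppose that the centre of one of the balls is within $110R$ of two broken lines. Then it is within $110R$ of a point of the first line at whose time the two lines are at most $440R$ apart. There $\tau\le0.44bR$. The centre is thus within $bR$ of $w$ or $w'$, contradicting their regularity. So one of the four lines is at distance more than $110R$ from all three centres, and hence more than $10R$ from $U_k$. By (i), move its corner in space by at most $2R$ to a $k$-regular cell. The induction hypothesis applies to both halves. The resulting path stays within $10^4bR\le R_{k+1}$ of the original segment.
\end{proof}

\subsection{Survival is an open condition}
\begin{Proposition}\label{prop:open}
Under Assumption~\ref{ass}, there are $\mu'<\mu$ and $\lambda'>\lambda$ with $\theta(\mu',\lambda')>0$, both for the given contact rule and for its time reversal.
\end{Proposition}
\begin{proof}
Take $\mu'=\mu-\delta_T/8$ and $\lambda'=\lambda+T^{-4d}$ in \eqref{eq:par}. Infect all particles in $\La_{3L}$ at time $0$, and let $W$ be all of space-time. Particles activated by time $T$ have labels below $\mu'$. So by Lemma~\ref{lem:surv}, at parameters $(\mu',\lambda)$ a path of duration $T^{2/3}$ starts in $\La_n$ with probability at least $1-\e$. The additional recovery marks hit a given such path with probability $o(1)$. Hence the cell $(0,0)$ is occupied with probability at least $3/4$.

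Let $j\ge1$, and choose $k$ with $R_k\le j<R_{k+1}$. By Lemma~\ref{lem:U} and \eqref{eq:A}, the hypotheses of Lemma~\ref{lem:reg}(iii) fail for $u=(0,0)$ and $u'=(0,j)$ with probability at most $9\sum_i(21b_i^2)^{d+1}\beta_i\le1/4$. By \ref{P}, with probability at least $1/2$ there is an infection path from $\La_{3L}\times\{0\}$ to $\La_{3L}\times\{jS\}$.

This holds for every $j$, and $\La_{3L}$ contains finitely many particles at time $0$. So with probability at least $1/2$ one of them starts arbitrarily long paths, and $\theta(\mu',\lambda')>0$. Reading the paths backwards from time $jS$ gives the same conclusion for the reversed rule.
\end{proof}

Theorem~\ref{th:crit} follows from Proposition~\ref{prop:open} in case (b) of Assumption~\ref{ass}, together with the monotonicity of $\theta$.

\section{Proof of Theorem~\ref{th:shape}}\label{sec:shape}
We return to the parameters $(\mu,\lambda)$. The scales \eqref{eq:scales} are now fixed, and constants may depend on them. By Proposition~\ref{prop:open}, the reversed rule also satisfies Assumption~\ref{ass}. Let $\tilde L,\tilde S$ be its cell dimensions, and set $C_0=4\max(1,S/L,\tilde S/\tilde L)$. Events indexed by a parameter hold \emph{with overwhelming probability} if the probabilities of their complements decay faster than any power of that parameter.

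\subsection{Gluing long paths}
For a large $N$, put $m_N=\lceil N^{1/4}\rceil$, and call an infection path \emph{long} if its duration is $m_N$. Write $(x,s)\prec(x',s')$ if $s'-s\ge C_0|x'-x|+\sqrt N$. The \emph{tube} of such a pair is the set of space-time points within distance $\sqrt N$ of the segment joining them.

\begin{Proposition}[Gluing]\label{prop:glue}
With overwhelming probability, $[-N^2,N^2]^{d+1}$ contains no $(\log N)^2$-fast point, and the following holds for all integer points $(x,s),(x',s')$ in $[-N,N]^{d+1}$.
\begin{enumerate}
\item Some particle in $x+\La_{\sqrt N}$ starts a long path at time $s$.
\item If $(x,s)\prec(x',s')$ and a particle $p$ at $(x,s)$ starts a long path, then $p$ starts at time $s$ an infection path in the tube that visits $x'$ during $[s'-m_N,s']$.
\item If in addition a particle $p'$ at $(x',s')$ ends a long path, then the tube contains an infection path on $[s,s']$ started by $p$ and ended by $p'$.
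\end{enumerate}
\end{Proposition}
\begin{proof}
The absence of fast points, in both directions of time, follows from Lemma~\ref{lem:speed}. In particular, each site carries at most $(\log N)^2$ particles, which we enumerate by their labels. By a union bound it suffices to treat fixed points and a fixed choice of $p$ and $p'$.

(i) By Assumption~\ref{ass} and Lemma~\ref{lem:speed}, with probability at least $c$ a long path starts from a given site at time $s$ and uses only particles that are within distance $N^{1/3}$ of it at that time. These events are independent for $N^{1/7}$ suitably spaced sites of $x+\La_{\sqrt N}$.

For the other two items, infect $p$ at time $s$ and let $W$ be the tube. Choose $k$ with $N^{1/6}\le R_k\le N^{1/5}$. By Lemma~\ref{lem:U}, with overwhelming probability $U_k$ does not meet $[-N^2,N^2]^{d+1}$. Suppose that this holds and that $p$ starts a long path. We claim the following.
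\begin{enumerate}[label=($**$),ref=($**$)]
\item\label{claim} If $(z,j)$ is $k$-regular and $(Lz,Sj)$ is within distance $N^{1/3}$ of the second half of the segment, then $Lz+\La_{3L}$ contains an infected particle at time $jS$.
\end{enumerate}
To see this, assign to each point $(y,t)$ of the first half of the long path the cell $(z_0,\lceil t/S\rceil)$ with $Lz_0$ nearest to $y$. By Lemma~\ref{lem:reg}(i), one of these cells is $k$-regular. That cell is not fast, so the path itself makes it occupied. The long path stays within distance $N^{1/3}$ of $(x,s)$. By the choice of $C_0$, Lemma~\ref{lem:reg}(iii) joins this cell to $(z,j)$. The boxes in \ref{P} along the oriented path lie in the tube, and \ref{claim} follows.

(ii) Apply Lemma~\ref{lem:reg}(ii) in the time direction. By \ref{claim}, for at least $cm_N$ of the times $jS\in[s'-m_N,s'-1]$ there is an infected particle within distance $4L$ of $x'$. Each time, given the past, it has probability at least $c$ of walking straight to $x'$ in unit time without recovering. The probability that $cm_N$ such attempts all fail is at most $\exp(-cm_N)$.

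(iii) Let $\Delta=S\tilde S$, let $t_1$ be the multiple of $\Delta$ nearest to $(s+s')/2$, and let $t_2=t_1+\Delta$. Call a particle \emph{forward} if it is infected at time $t_1$. Call it \emph{backward} if it starts a path in the tube on $[t_2,s']$ that is ended by $p'$. Take $m_N$ consecutive sites in direction $e_1$, starting next to $(x+x')/2$. By \ref{claim} and Lemma~\ref{lem:reg}(ii), at least $3/4$ of them are within distance $4L$ of a forward particle at time $t_1$. By the same argument for the reversed rule, at least $3/4$ of them are within distance $4\tilde L$ of a backward particle at time $t_2$. With overwhelming probability, no particle that visits the tube during $[t_1,t_2]$ makes more than $D=\log N/\sqrt{\log\log N}$ jumps in this interval.

Using sites spaced at least $(\log N)^2$ apart, we find $N^{1/5}$ disjoint pairs $(f,g)$ of a forward and a backward particle, possibly with $f=g$, with two properties: $|X_f(t_1)-X_g(t_2)|\le C$, and both particles are displaced by at most $D$ between $t_1$ and $t_2$.

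The existence and the choice of such pairs depend only on what the particles do outside $(t_1,t_2)$. Condition on this. Inside the interval, the particles are independent random walk bridges with independent marks. Each coordinate of the walk is displaced by $i$ in time $t\le\Delta$ with probability comparable to $(t/2d)^{|i|}/|i|!$. Hence
\[p_{\Delta/3}(y,y')\ge c\,3^{-d|y-y'|}p_\Delta(y,y').\]
For a pair with $f\ne g$, consider the following event. Neither particle has a mark in $[t_1,t_2]$. The particle $g$ reaches $X_g(t_2)$ in the first third of the interval and then stays there. The particle $f$ does not move in the first third, and in the second third it makes a prescribed closed tour of bounded length that enters and leaves $X_g(t_2)$. This event has conditional probability at least $c\,9^{-dD}=N^{-o(1)}$. It passes the infection from $f$ to $g$ inside the tube. If $f=g$, we require instead that the particle has no mark and follows a shortest lattice path, which has conditional probability at least $c$. The pairs are conditionally independent, so all of them fail with probability at most $\exp(-N^{1/5-o(1)})$.
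\end{proof}

\subsection{Passage times to half-spaces}
We use the linear upper bound of \cite[Theorem~1]{KS05}. It states that, with instantaneous transmission and no recovery, the expected number of infected particles outside $\La_{Ct}$ at time $t$ is at most $2e^{-t}$ for some $C$ and all large $t$. A particle that leaves $\La_{2Ct}$ before time $t$ is still outside $\La_{Ct}$ at time $t$ with probability at least $1/2$. That process dominates ours. So by the Mecke equation and a union bound there is $C_1$ such that, with overwhelming probability,
\begin{equation}\label{eq:lin}
\text{every infection path starting in $\La_t$ at time $0$ stays in $\La_{C_1t}$ until time $t$.}
\end{equation}

Let $e\in\R^d$ be a Euclidean unit vector and $\ell$ a positive integer. Consider the infection paths that start in $\La_{\ell^{2/3}}$ at time $0$ and stay in $\{x\cdot e\ge-\ell^{3/4}\}$. Let $\tau_\ell$ be the minimum of $3C_0\ell$ and the first integer time by which one of them reaches $\{x\cdot e\ge\ell\}$.

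We call a family of events $(E_t)$ \emph{negligible} if $\sum_j\P(E_{2^jq})<\infty$ for every dyadic rational $q>0$, the sum being over large $j$.

\begin{Lemma}[Time constant]\label{lem:time}
There is $g(e)\in[c,3C_0]$, with $c>0$ independent of $e$, such that for every $\kappa>0$ the events $\{|\tau_\ell-g(e)\ell|>\kappa\ell\}$ are negligible. Moreover, $\tau_\ell<3C_0\ell$ with overwhelming probability.
\end{Lemma}
\begin{proof}
We use Proposition~\ref{prop:glue} with $N=\ell^{11/10}$. The last claim follows from its items (i) and (ii), with $x'$ next to $2\ell e$.

Let $\ell/2\le\ell'\le2\ell$. Split $\omega$ into $\omega^-$ and $\omega^+$ according to whether or not $X_p(0)\cdot e<\ell+\ell^{3/4}/2$. Split an independent copy $\tilde\omega$ in the same way. Then $\omega^1=\omega^-\cup\tilde\omega^+$ and $\omega^2=\tilde\omega^-\cup\omega^+$ are independent copies of $\omega$. Let $\tau$ be the value of $\tau_\ell$ in $\omega^1$. Let $y$ be the point where a path realising it first enters $\{x\cdot e\ge\ell\}$, or $y=0$ if there is no such path. Let $y'$ be a site nearest to $y+3\ell^{3/4}e$, and let $s'=\lceil\tau+\ell^{4/5}\rceil$. Let $\tau'$ be the value of $\tau_{\ell'}$ in $\omega^2$ viewed from $(y',s')$. By stationarity, $\tau'$ is independent of $\tau$ and distributed as $\tau_{\ell'}$.

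With overwhelming probability, both times are realised by paths, and by the speed bound these paths lie in $[-N,N]^{d+1}$ and last longer than $m_N+1$. Also, no particle that visits $\La_N$ during $[0,N]$ moves by more than $\ell^{2/3}$ in this interval. The first path then uses only particles of $\omega^-$ and the second only particles of $\omega^+$, so both are paths of $\omega$. Proposition~\ref{prop:glue}(iii) joins the first path at time $\tau-1-m_N$ to the second at time $s'+m_N$. Hence, with overwhelming probability,
\begin{equation}\label{eq:sub}
\tau_{\ell+\ell'}\le\tau+\tau'+2\ell^{4/5}.
\end{equation}

It follows that $\E\tau_{\ell+\ell'}\le\E\tau_\ell+\E\tau_{\ell'}+C(\ell+\ell')^{4/5}$ for $\ell/2\le\ell'\le2\ell$. By \cite[Theorem~23]{dBE}, an inequality of this form, with an increasing error $\phi(\ell+\ell')$ such that $\int_1^\infty\phi(t)t^{-2}\,dt<\infty$, implies that $\E\tau_\ell/\ell$ converges. The limit $g(e)$ is at most $3C_0$, and it is at least $c$ by \eqref{eq:lin}.

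Now let $\ell_j=2^jq$ and $Y_j=\tau_{\ell_j}/\ell_j\le3C_0$. Squaring \eqref{eq:sub} with $\ell=\ell'=\ell_j$ and using independence gives
\[\E Y_{j+1}^2\le\E Y_j^2-\tfrac12\Var Y_j+C\ell_j^{-1/5}.\]
So $\sum_j\Var Y_j<\infty$, and Chebyshev's inequality completes the proof.
\end{proof}

\subsection{The shape}
Define
\[\cK=\{v\in\R^d:v\cdot e\le1/g(e)\text{ for all unit vectors }e\}.\]
By Lemma~\ref{lem:time}, $\cK$ is compact and convex and has $0$ in its interior. Below we use Proposition~\ref{prop:glue} with $N=t^{11/10}$.

\begin{Lemma}[Upper bound]\label{lem:upper}
For every $\kappa>0$, the events that some infection path starting in $\La_{t^{3/4}}$ at time $0$ leaves $(1+\kappa)t\cK$ by time $t$ are negligible.
\end{Lemma}
\begin{proof}
By compactness, finitely many of the half-spaces $\{v\cdot e\le(1+\kappa/2)/g(e)\}$ have their intersection inside $(1+\kappa)\cK$. So it suffices to fix $e$ and consider a path that reaches $\{x\cdot e\ge(1+\kappa/2)t/g(e)\}$ by time $t$. Stop it when it first does so. Let $\ell=qt$, where $q$ is a dyadic rational with $1+\kappa/4<qg(e)<1+\kappa/2$. Put $\kappa'=\kappa/(24C_0)$. We may assume \eqref{eq:lin} and the conclusions of Proposition~\ref{prop:glue}.

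Let $s$ be the supremum of the times at which the path is in $\{x\cdot e\le t^{4/5}\}$. Let $x'$ be its position at time $s'=\lceil s\rceil+m_N$. Then $x'\in\La_{C_1t}$ and $0\le x'\cdot e\le2t^{4/5}$. There is a deterministic set of integer points $(y,s_0)$ with $-d\le y\cdot e\le0$, of cardinality bounded in $t$, with the following property: for every possible $(x',s')$, one of its points has $|y-x'|\le\kappa't$ and $2C_0\kappa't\le s'-s_0\le3C_0\kappa't$.

By Proposition~\ref{prop:glue}(i) and (iii), a particle within distance $\sqrt N$ of $y$ at time $s_0$ is joined to our path at time $s'$. The combined path stays in $\{(x-y)\cdot e\ge-\ell^{3/4}\}$ and reaches $\{(x-y)\cdot e\ge\ell\}$ within time $(1+\kappa/8)t$. So $\tau_\ell$, viewed from $(y,s_0)$, is at most $(1+\kappa/8)t+1$, whereas $g(e)\ell>(1+\kappa/4)t$. Lemma~\ref{lem:time} and a union bound over $(y,s_0)$ finish the proof.
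\end{proof}

\begin{Lemma}[Exposed points]\label{lem:exposed}
Let $v$ be an exposed point of $\cK$ and let $\kappa'>0$. Outside a negligible family of events, some infection path of duration at most $t$ starts in $\La_{t^{3/4}}$ at time $0$ and ends within distance $\kappa't$ of $tv$.
\end{Lemma}
\begin{proof}
Choose $e$ such that $v$ is the unique maximiser of $w\cdot e$ over $w\in\cK$. By compactness there is $\kappa>0$ such that every $w\in(1+\kappa)\cK$ with $w\cdot e\ge v\cdot e-\kappa$ is within distance $\kappa'$ of $v$. Let $\ell=qt$, with $q>0$ a dyadic rational in $(1/g(e)-\kappa,1/g(e))$. By Lemma~\ref{lem:time}, outside a negligible family, $\tau_\ell\le t$ and $\tau_\ell$ is realised by a path. Its endpoint $y$ satisfies $y\cdot e/t\ge q\ge v\cdot e-\kappa$. By Lemma~\ref{lem:upper} we may also assume that $y/t\in(1+\kappa)\cK$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:shape}]
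Fix $\kappa$, and let $\kappa'>0$ be small in terms of $\kappa$. Let $\mathcal T$ be a finite union of sequences $(2^jq)_j$, with $q$ a dyadic rational, such that the ratio of large consecutive elements of $\mathcal T$ is at most $1+\kappa'$. By the Borel--Cantelli lemma, almost surely a given negligible family occurs for only finitely many $t\in\mathcal T$, and the conclusions of Proposition~\ref{prop:glue} hold for all large $N$. The upper bound in (i) follows from Lemma~\ref{lem:upper} and the monotonicity of $\cV_t$.

The set $\cK$ is the closed convex hull of its exposed points \cite[Theorem~18.7]{Ro}. By Carath\'eodory's theorem, it has a finite $\kappa'$-net of points $w=\sum_{i=0}^dq_iv_i$, where the $v_i$ are exposed and the $q_i$ are positive dyadic rationals with $\sum_iq_i\le1$. For such a $w$ and for $t_0\in\mathcal T$, apply Lemma~\ref{lem:exposed} to each $v_i$, with time $q_it_0$, viewed from an integer point nearest to
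\[\Big(t_0\sum_{l<i}q_lv_l,\ \ t_0\sum_{l<i}q_l+3C_0(i+1)\kappa't_0\Big).\]
Almost surely, for all large $t_0\in\mathcal T$ and all $w$ in the net, these $d+1$ paths exist. Taking the precision in Lemma~\ref{lem:exposed} small enough, each of them covers a distance of order $t_0$. By the speed bound, each lasts longer than $\sqrt{t_0}$.

Let $p$ be a particle at the origin at time $0$ whose infection survives. In particular, $p$ starts a long path. Given a large $t$, choose $t_0\in\mathcal T\cap[(1-\kappa)t,(1-\kappa/2)t]$. The time gaps of $3C_0\kappa't_0$ allow us to use Proposition~\ref{prop:glue}(iii) to join $p$ to the first of the $d+1$ paths, and each of them to the next. So for each $w$ in the net, an infected particle starts a long path at an integer point $(x_w,s_w)$ with
\[|x_w-t_0w|\le2\kappa't,\qquad s_w\le(1+C\kappa')t_0\le(1-\kappa/4)t.\]
Let $x'$ be a site within distance $\sqrt t$ of $(1-\kappa)t\cK\subset t_0\cK$. It is within distance $4\kappa't$ of some $x_w$, and for small $\kappa'$ this gives $(x_w,s_w)\prec(x',\lfloor t\rfloor)$. Proposition~\ref{prop:glue}(ii) now gives item (ii) of the theorem, and with it the lower bound in (i).

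Finally, suppose that a particle in $(1-\kappa)t\cK$ at time $t$ is infected in the process started from all particles. It then ends an infection path on $[0,t]$. At time $\lfloor t\rfloor$, the particle carrying this path ends a long path and is at a site $x'$ as above. By Proposition~\ref{prop:glue}(iii) it is infected from $p$, and hence so is the rest of the path. The converse implication is immediate, and (iii) follows.
\end{proof}

\end{document}
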